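\documentclass[a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[top=1in,bottom=1in,left=1.25in,right=1.25in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{rk}[thm]{Remark}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\newtheorem*{prop*}{Proposition}
\newtheorem*{thm*}{Theorem}
\newcommand\CC{\mathbb{C}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\QQ{\mathbb{Q}}
\newcommand\one{\mathbf{1}}
\newcommand\cA{\mathcal{A}}
\newcommand\cC{\mathcal{C}}
\newcommand\cD{\mathcal{D}}
\newcommand\cF{\mathcal{F}}
\newcommand\cG{\mathcal{G}}
\newcommand\cH{\mathcal{H}}
\newcommand\cM{\mathcal{M}}
\newcommand\cR{\mathcal{R}}
\newcommand\cS{\mathcal{S}}
\newcommand\cT{\mathcal{T}}
\newcommand\cU{\mathcal{U}}
\newcommand\cY{\mathcal{Y}}
\DeclareMathOperator{\FK}{FK}
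\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Cotor}{Cotor}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\br}{br}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\pr}{pr}

\title{Cohomology of the finite dimensional Fomin--Kirillov algebras and of their Drinfeld doubles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the cohomology ring of the Drinfeld double of the bosonization of the complex Fomin--Kirillov algebra $\FK(n)$, for $n=3,4,5$. It is the Coulomb branch algebra of a prehomogeneous vector space that comes from the Lie algebra $G_2$, $F_4$ or $E_8$, respectively. We also give a formula for all the graded Betti numbers of $\FK(n)$, and we find the rate of growth of its Hochschild cohomology.
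\end{abstract}

\section{Introduction}

The \textbf{Fomin--Kirillov algebras} $\FK(n)$ are quadratic algebras that originate in Schubert calculus \cite{FK}. For $n=3,4,5$ they are Nichols algebras over the symmetric group $S_n$, of dimensions $12$, $576$ and $8294400$ (see \cite{MS,GG}), whereas for $n\geqslant 6$ they are now known to be infinite dimensional \cite{AAHLRV,Zh}. The Yoneda algebra of $\FK(3)$ was found by \c{S}tefan and Vay \cite{SV} (see also \cite{He}), and its Hochschild cohomology by Herscovich and Li \cite{HL}. The Betti numbers of $\FK(4)$ are treated by computer in \cite{Li}. Chang \cite{Ch} described the cohomology of the Nichols algebra of transpositions by means of compactified Hurwitz spaces, and computed the Poincar\'e series of its invariant part for $n\leqslant 4$. For $n=5$ his description depends on a conjecture about an Igusa zeta function.

Each of these Nichols algebras is one half of a quantum group, namely the Drinfeld double $D$ of $\FK(n)\#\CC S_n$ (see \cite{PV}). By a theorem of Ginzburg and Kumar \cite{GK}, the cohomology of a usual small quantum group is the algebra of functions on a nilpotent cone. The purpose of this article is to find the variety that takes the place of the nilpotent cone for $D$. It is built from the following group $G$ and representation $V$, where $\det$ is always the determinant of the first factor:
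\begin{equation}\label{eq:table}
\begin{array}{c|l|l|c}
n & G & V & r=\operatorname{rk}G\\ \hline
3 & \GL_2 & \Sym^3\CC^2\otimes\det^{-1} & 2\\
4 & \{(g,h)\in \GL_3\times\GL_2 \mid \det g=\det h\} & \Sym^2\CC^3\otimes(\CC^2)^* & 4\\
5 & \{(g,h)\in \GL_4\times\GL_5 \mid (\det g)^2=\det h\} & \CC^4\otimes\Lambda^2\CC^5\otimes\det^{-1} & 8
\end{array}
\end{equation}
Here $\operatorname{Lie}G$ and $V$ are the components of degrees $0$ and $1$ of a grading of $G_2$, $F_4$ or $E_8$. Our main result is the following.

\begin{thm*}[see Theorem \ref{thm:main}]
For $n=3,4,5$, the bigraded algebra $H^\bullet(D,\CC)$ is isomorphic to the Coulomb branch algebra $\cA(G,V)$ of Braverman, Finkelberg and Nakajima.
\end{thm*}

Hence the support variety of $D$ has dimension $4$, $8$ or $16$, and the Hilbert series of $H^\bullet(D,\CC)$ is an explicit sum over the coweights of $G$ (see Corollary \ref{cor:monopole}).

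The article is arranged in the following way. Section \ref{sec:gen} fixes the notation and recalls the tools. In Section \ref{sec:small} we show that Chang's compactification is a small resolution, with no assumption when $n=5$. In Section \ref{sec:yoneda} we deduce the Betti numbers of $\FK(n)$. They involve certain smooth projective varieties $\cH_\lambda$ and two elementary functions $N$ and $\delta$, all defined in Subsection \ref{ss:preh}.

\begin{prop*}[see Proposition \ref{prop:betti} and Corollary \ref{cor:growth}]
For $n=3,4,5$,
\[ \sum_{i,m}\dim\Ext^{i}_{\FK(n)}(\CC,\CC)_m\,u^it^m=\sum_{\lambda}u^{\delta(\lambda)}t^{N(\lambda)}\sum_j\dim H^j(\cH_\lambda)\,u^j, \]
where $\lambda$ runs over the dominant rational coweights of $G$. Moreover, $\sum_{i\leqslant k}\dim\HH^i(\FK(n))$ grows like $k^2$, $k^4$ and $k^8$, respectively.
\end{prop*}

Section \ref{sec:sheaves} is the core of the article: it identifies a derived category of graded $D$-modules with a category of sheaves on the loop space of $[V/G]$. The main theorem is deduced from this in Section \ref{sec:ring}. We do not determine the products in the Yoneda algebra or in the Hochschild cohomology of $\FK(4)$ and $\FK(5)$ themselves.

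Besides \cite{Ch}, we rely on the equivalence of Kapranov and Schechtman \cite{KS}, who also proposed extending it to Yetter--Drinfeld modules, and on the pavings of Goresky, Kottwitz and MacPherson \cite{GKM}. The idea of realizing modules over a quantum group as factorizable sheaves is that of \cite{BFS}. Sheaves on quotients of loop spaces are studied in \cite{BKV}, and Coulomb branch algebras act on the homology of affine Springer fibers by \cite{GaK,HKW}. The comparison of categories through standard objects follows the pattern of \cite{BGS}.

\section{Generalities}\label{sec:gen}

Throughout, $n\in\{3,4,5\}$, $\Gamma=S_n$, $O=\CC[[z]]$ and $K=\CC((z))$. All coefficients are complex, and all functors between sheaves are derived. We write $x^+=\max(x,0)$.

\subsection{The algebras and their modules}

Let $\cC$ be the semisimple braided category of finite dimensional Yetter--Drinfeld modules over $\Gamma$, that is, of equivariant vector bundles on $\Gamma$. Let $B$ be the Nichols algebra of the object spanned by elements $x_\tau$, where $\tau$ is a transposition and $g\cdot x_\tau=\sgn(g)x_{g\tau g^{-1}}$. By \cite{Ve}, $\FK(n)$ is the image of $B$ under the braided autoequivalence of $\cC$ given by a $2$-cocycle of $\Gamma$. This functor preserves the underlying $\Gamma$-graded spaces and fixes the objects of trivial $\Gamma$-degree. We may therefore work with $B$.

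By \cite{Be}, the finite dimensional $\ZZ$-graded $D$-modules are then equivalent to the finite dimensional $\ZZ$-graded left Yetter--Drinfeld modules over $B$ in $\cC$. Let $\cM$ be the direct summand of this category formed by the modules whose component of degree $a$ involves only $\Gamma$-degrees of sign $(-1)^a$. If $\one\langle m\rangle$ is the trivial module placed in degree $m$, then
\[ H^i(D,\CC)=\bigoplus_{m\in2\ZZ}H^i(D,\CC)_m,\qquad H^i(D,\CC)_m=\Ext^i_{\cM}(\one\langle m\rangle,\one), \]
and the product is the Yoneda product. It is graded commutative.

Let $\cM_+\subseteq\cM$ consist of the modules living in degrees $\geqslant1$. For a simple object $\sigma\in\cC$ whose $\Gamma$-degrees have sign $(-1)^a$, the \textbf{Verma module} $M(a,\sigma)=B\otimes\sigma$ is induced from the trivial comodule $\sigma$ placed in degree $a$. A \textbf{Verma flag} is a finite filtration whose quotients are Verma modules.

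\begin{fact}\label{fact:verma}
\begin{enumerate}
\item $\Ext^i_{\cM}(M(a,\sigma),M)=\Hom_{\cC}(\sigma,\Cotor^i_B(\one,M)_a)$.
\item Every object of $\cM_+$ embeds in an object of $\cM_+$ that is cofree as a comodule.
\item $\cM_+$ has enough projectives, they have Verma flags, and each Verma module in $\cM_+$ has a finite resolution by them. The inclusion $\cM_+\subseteq\cM$ preserves $\Ext$ groups.
\item A module has a Verma flag if and only if it is free over $B$.
\end{enumerate}
\end{fact}

\begin{proof}
Forgetting the action has the exact left adjoint $B\otimes-$, which gives (1). Forgetting the coaction has the right adjoint $B\otimes-$, which gives (2). For (4), the lowest component of a free module is coinvariant, and it generates a sum of Verma modules with free quotient. Finally, consider the graded comodules living in degrees $\geqslant 1$. Cobar resolutions stay among them, so their $\Ext$ groups are those of all graded comodules. The simple comodule $\sigma$ in degree $a$ has a projective cover among them, whose other composition factors have degrees $<a$. Inducing these covers, and arguing by induction on $a$, gives (3).
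\end{proof}

\subsection{The prehomogeneous spaces}\label{ss:preh}

Let $(G,V)$ be as in \eqref{eq:table}. We recall from \cite{WY,Ch} that $\dim G=\dim V$ and that $G$ has an open orbit $V^\circ=Gv_0$, the stabilizer of $v_0$ being $\Gamma$. Its complement is defined by the \textbf{discriminant} $\Delta$, which satisfies $\Delta(hv)=\chi(h)\Delta(v)$, where $\chi=\det_V=\det^2$. The restriction of $\det$ to $\Gamma$ is the sign. The derived group of $G$ is simply connected, so the centralizer $G^\gamma$ of a semisimple element $\gamma$ is connected.

Let $\Lambda$ be the coweight lattice of the diagonal torus and $\Lambda_\QQ=\Lambda\otimes\QQ$; we write $\Lambda^+$ and $\Lambda_\QQ^+$ for the dominant elements. Letting $\mu$ run over the weights of $V$ and $\alpha$ over all the roots of $G$, put
\[ N(\lambda)=\sum_\mu\mu(\lambda),\qquad \nu(\lambda)=\sum_\mu\lceil\mu(\lambda)\rceil^+-\sum_\alpha\lceil\alpha(\lambda)\rceil^+,\qquad \delta(\lambda)=2\nu(\lambda)-N(\lambda). \]
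If $\lambda\in\Lambda$, then $N(\lambda)$ is even and $\delta(\lambda)=\sum_\mu|\mu(\lambda)|-\sum_\alpha|\alpha(\lambda)|$.

Given $\lambda\in\Lambda_\QQ$, let $\gamma=\exp(2\pi i\lambda)$. Let $P_\lambda\subseteq G^\gamma$ be the parabolic subgroup whose roots satisfy $\alpha(\lambda)\in\ZZ_{\geqslant0}$, and let $V_\lambda$ be the sum of the weight spaces with $\mu(\lambda)\in\ZZ_{\geqslant0}$. The \textbf{Hessenberg variety} of $\lambda$ is
\[ \cH_\lambda=\{h\in G\mid h^{-1}v_0\in V_\lambda\}/P_\lambda . \]
The group $\Gamma$ acts on it, and $h\mapsto h\gamma h^{-1}$ maps it to $\Gamma$. Each nonempty fiber of this map is the zero locus of a transversal section of the bundle on $G^\gamma/P_\lambda$ associated with $V^\gamma/V_\lambda$. Thus $\cH_\lambda$ is smooth and projective.

\subsection{The Coulomb branch algebra}\label{ss:coulomb}

Let $\Gr=G(K)/G(O)$ and $X=[V(O)/G(O)]$, and set
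\[ \cR=\big[\{(h,v)\in\Gr\times V(O)\mid h^{-1}v\in V(O)\}/G(O)\big]. \]
This stack classifies two $G$-bundles on the formal disc, identified on the punctured disc, together with a section of $V$ that is regular for both. The map $\pr:\cR\to X$, $(h,v)\mapsto v$, is ind-proper. Let $\cR_m$ be the part where $\val\chi(h)=m$. The \textbf{Coulomb branch algebra} $\cA=\cA(G,V)$ of \cite{BFN} is the equivariant Borel--Moore homology of $\cR$, graded by
\[ \cA^i_m=H^{i+m}(\cR_m,\pr^!\CC). \]
This group is the colimit, over the closed parts of $\cR_m$ that are proper over $X$, of the groups $\Hom_X(\pr_*\CC,\CC[i+m])$, computed on jets. To multiply two classes, one considers the stack of three bundles with a common section. One pulls back to it the class attached to one consecutive pair, composes with the class attached to the other pair, and pushes forward by forgetting the middle bundle (see \cite{BFN}, Section 3).

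The part $\cR_\lambda$ lying over the orbit of $z^\lambda$ is the quotient of the vector space $V(O)\cap z^\lambda V(O)$ by a group. Its relative dimension over $X$ is $-\nu(\lambda)$, so its fundamental class has bidegree $(\delta(\lambda),N(\lambda))$.

\begin{fact}[\cite{BFN}, Sections 2, 5 and 6]\label{fact:bfn}
The algebra $\cA$ is a commutative, finitely generated, normal domain of dimension $2r$. As a bigraded space it is the sum over $\lambda\in\Lambda^+$ of the cohomology of the classifying space of the centralizer of $\lambda$, shifted by $(\delta(\lambda),N(\lambda))$.
\end{fact}

\subsection{Factorizable sheaves}

We stratify the space $\Sym^N\CC$ of effective divisors of degree $N$ by multiplicities, and call $N\cdot0$ its \textbf{origin}. Let $\mathcal V$ be a $\CC$-linear abelian braided category with exact tensor product. A \textbf{factorizable system} is a sequence of $\mathcal V$-valued perverse sheaves $F_N$ on $\Sym^N\CC$, constructible for this stratification, with $F_0=\one$. It comes with isomorphisms $F_{N_1+\dots+N_k}\cong F_{N_1}\boxtimes\dots\boxtimes F_{N_k}$ over $\prod_j\Sym^{N_j}U_j$, for all disjoint discs $U_j$, which are associative and compatible with the braiding.

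\begin{thm}[\cite{KS}, Section 3.3]\label{thm:ks}
There is an equivalence $A\mapsto(L_N(A))_N$ from connected graded bialgebras in $\mathcal V$ to factorizable systems. At the origin, the stalk of $L_N(A)$ has cohomology $\Tor_i^A(\one,\one)_N$ in degree $-i$ and, dually, its costalk has cohomology $\Cotor^i_A(\one,\one)_N$ in degree $i$. Nichols algebras correspond to the systems of intermediate extensions from the open strata.
\end{thm}

Put $I_N=L_N(B)$. We define a \textbf{module system} to be a sequence $(F_N)_{N\geqslant1}$ of $\cC$-valued perverse sheaves as above, with compatible isomorphisms
\begin{equation}\label{eq:fact}
F_{N_1+\dots+N_k}\cong\bigoplus_j I_{N_1}\boxtimes\dots\boxtimes F_{N_j}\boxtimes\dots\boxtimes I_{N_k}\qquad\text{over }\prod_j\Sym^{N_j}U_j,
\end{equation}
where $F_0=0$.

\begin{lem}\label{lem:ks}
There is an equivalence $M\mapsto(L_N(M))_N$ from Yetter--Drinfeld modules over $B$ in degrees $\geqslant1$, with finite dimensional components, to module systems. It has the following properties.
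\begin{enumerate}
\item The stalk of $L_N(M)$ at the origin has cohomology $\Tor^B_i(\one,M)_N$ in degree $-i-1$.
\item If $M$ has lowest degree $a$, then $L_N(M)=0$ for $N<a$, and $L_a(M)$ is the constant sheaf $M_a[1]$ on the main diagonal $\CC\subseteq\Sym^a\CC$.
\item For $M\in\cM_+$, $a\geqslant1$ and all $i$, the functor $L_a$ induces an isomorphism
\[ \Ext^i_\cM(M(a,\sigma),M)\longrightarrow\Hom\big(L_aM(a,\sigma),L_aM[i]\big). \]
\end{enumerate}
\end{lem}

\begin{proof}
Apply Theorem \ref{thm:ks} to the category $\mathcal V$ of pairs $W_0\oplus\epsilon W_1$ of objects of $\cC$, with $\epsilon^2=0$. A factorizable system with constant term $(I_N)$ is the same as a module system. A connected bialgebra with constant term $B$ has the form $B\oplus\epsilon\Theta$, where $\Theta$ is a Hopf bimodule in degrees $\geqslant1$. By \cite{BD}, the Hopf bimodules are the $\Theta=M\otimes B$, with $M$ a Yetter--Drinfeld module. This gives the equivalence, which is exact since both categories are abelian.

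The coefficient of $\epsilon$ in the bar complex is $(\one\otimes^L_B\Theta\otimes^L_B\one)[1]=(\one\otimes_B^LM)[1]$. This proves (1). Dually, the costalk has cohomology $\Cotor^i_B(\one,M)_N$ in degree $i+1$. If $L_{N'}(M)=0$ for all $N'<N$, then $L_N(M)$ is supported on the main diagonal by \eqref{eq:fact}, so (2) follows from (1).

By (2), the costalk formula and Fact \ref{fact:verma}(1), the two sides of (3) have the same dimension. The map is injective for $i=0$, because $L_a$ is exact and does not vanish on a nonzero quotient of $M(a,\sigma)$. It is a morphism of $\delta$-functors in $M$, and both are effaceable in positive degrees by Fact \ref{fact:verma}(2). Hence it is an isomorphism.
\end{proof}

\section{The small resolution of the Hurwitz space}\label{sec:small}

The goal of this section is to realize the sheaves $I_N$ as direct images of constant sheaves.

\subsection{The spaces and their fibers}

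Let $P$ be a $G$-bundle on $\CC$ and $v$ a section of the associated bundle $V_P$. Where $\Delta(v)\neq0$, the pair $(P,v)$ is the same as a $\Gamma$-cover, since $[V^\circ/G]=B\Gamma$. Let $Q_N$ be the moduli space of the pairs for which the divisor of $\Delta(v)$ is finite of degree $N$, together with a \textbf{marking}, that is, a point of the cover over the end of the positive real axis. Extending the cover to an orbifold point at infinity, we see that $Q_N$ is the marked compactification of \cite{Ch}.

\begin{fact}[\cite{Ch}, see Section 1.1]\label{fact:chang}
The space $Q_N$ is smooth of dimension $N$, and the map $\br:Q_N\to\Sym^N\CC$ given by the divisor of $\Delta(v)$ is proper. Over the reduced divisors, $Q_N$ is the Hurwitz space of marked $\Gamma$-covers whose local monodromies are transpositions.
\end{fact}

The group $\Gamma$ changes the marking, and the monodromy at infinity is an equivariant map $Q_N\to\Gamma$ whose values have sign $(-1)^N$. So $\br_*\CC$ takes values in $\cC$. Cutting and gluing covers gives the \textbf{factorization} property: over $\prod_j\Sym^{N_j}U_j$, the space $Q_{N_1+\dots+N_k}$ is the product of the corresponding open parts of the $Q_{N_j}$. This uses paths from the discs to the marking. A change of paths acts by Hurwitz moves, that is, by the braiding of $\cC$.

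Let $\Sp_N=\coprod_{g\in\Gamma}\Sp_{g,N}$ be the reduced fiber over the origin. Choose a maximal torus containing $g$, and write $g=\exp(2\pi i\xi)$ with $\xi$ a rational coweight of it. Then $v_g=z^\xi v_0\in V(K)$ defines the cover of the punctured disc with monodromy $g$, and
\[ \Sp_{g,N}=\{h\in\Gr\mid h^{-1}v_g\in V(O),\ \val\Delta(h^{-1}v_g)=N\}. \]

\begin{prop}\label{prop:paving}
The variety $\Sp_N$ has a $\Gamma$-stable filtration by closed subsets whose successive differences are indexed by the $\lambda\in\Lambda_\QQ^+$ with $N(\lambda)=N$ and $\cH_\lambda\neq\emptyset$. The piece indexed by $\lambda$ is an iterated affine space bundle over $\cH_\lambda$, of total dimension $N-\nu(\lambda)$. The pieces of $\Sp_{1,N}$ are those with $\lambda\in\Lambda$.
\end{prop}

\begin{proof}
We apply \cite{GKM}, Sections 3.2--3.8, with $x=-\xi$ and $y=s=t=0$. Their hypothesis that $v_0$ is good holds because $\operatorname{Lie}(G)v_0=V$. The orbits on $\Gr$ of the parahoric subgroup attached to $x$ are those of the points $z^{\xi-\lambda}$, with $\lambda\in\xi+\Lambda$ taken modulo the Weyl group of $G^g$. On such an orbit $\val\Delta(h^{-1}v_g)=N(\lambda)$. By \emph{loc.\ cit.}, the locus $h^{-1}v_g\in V(O)$ in this orbit is an iterated affine space bundle over the fiber of $\cH_\lambda\to\Gamma$ at $g$, of dimension
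\[ \sum_\alpha(-\lceil\alpha(\lambda)\rceil)^+-\sum_\mu(-\lceil\mu(\lambda)\rceil)^+=\sum_\mu\lceil\mu(\lambda)\rceil-\sum_\alpha\lceil\alpha(\lambda)\rceil-\nu(\lambda). \]
The map $\operatorname{Lie}(G)\to V$ given by $v_0$ is an isomorphism commuting with $g$, so the fractional parts of the $\mu(\lambda)$ and of the $\alpha(\lambda)$ have the same sum. The dimension is thus $N(\lambda)-\nu(\lambda)$. The centralizer of $g$ in $\Gamma$ acts through the parahoric subgroup. It remains to collect all $g$, and to order the pieces by the dimension of the orbits.
\end{proof}

\subsection{Smallness}

\begin{lem}\label{lem:delta}
Let $0\neq\lambda\in\Lambda$ and write $N(\lambda)=2s$. Then $\delta(\lambda)\geqslant2$. If $s\geqslant3$ is odd, then $\delta(\lambda)\geqslant4$.
\end{lem}

\begin{proof}
The integer $\delta(\lambda)$ is even and $\delta(-\lambda)=\delta(\lambda)$, so we may assume that $s\geqslant0$ and that $\lambda$ is dominant. For any set $J$ of weights we have
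\begin{equation}\label{eq:J}
\nu(\lambda)\geqslant\sum_{\mu\in J}\mu(\lambda)-\sum_{\alpha>0}\alpha(\lambda).
\end{equation}
We write $\lambda=(e;f)$, where $e$ and $f$ are nonincreasing sequences of integers and $s=\sum e_k$.

If $n=3$, the weights are $2e_1-e_2$, $e_1$, $e_2$ and $2e_2-e_1$. Taking the first three in \eqref{eq:J} gives $\delta\geqslant2e_1$, which suffices.

If $n=4$, then $\sum f_k=s$ and the weights are $e_i+e_j-f_k$, with $i\leqslant j$. Take $ij\in\{11,12,13\}$ for $k=1$, and $ij\neq33$ for $k=2$. Then \eqref{eq:J} reads $\nu\geqslant s+e_1$, so $\delta\geqslant2e_1$. This suffices unless $e=(c,c,c)$ with $c\in\{0,1\}$. In that case $\delta\geqslant4\sum_k|2c-f_k|\geqslant4$.

If $n=5$, then $\sum f_i=2s$ and the weights are $e_k+f_i+f_j-s$, with $i<j$. Take $ij\neq45$ for $k=1$, $i\leqslant2$ for $k=2$, $ij\in\{12,13,14,23,24\}$ for $k=3$, and $ij\in\{12,13,14\}$ for $k=4$. These $24$ weights add up to
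\[ 9e_1+7e_2+5e_3+3e_4+14f_1+12f_2+9f_3+8f_4+5f_5-24s. \]
Hence $\nu\geqslant f_1+f_2+f_4$, that is,
\[ \delta\geqslant f_1+(f_2-f_3)+(f_4-f_5). \]
This suffices unless $f$ is one of $(0,0,0,0,0)$, $(2,2,2,2,2)$, $(2,1,1,1,1)$ and $(2,2,2,0,0)$. In the first two cases $\delta\geqslant4\sum_k|e_k+2f_1-s|\geqslant4$. In the last two, $s=3$. Put $\psi(x)=\sum_{i<j}|x+f_i+f_j-3|$, so that
\[ \delta=(\psi(e_1)-6e_1)+(\psi(e_2)-2e_2)+(\psi(e_3)+2e_3)+(\psi(e_4)+6e_4)-2\sum_{i<j}(f_i-f_j). \]
For $f=(2,1,1,1,1)$ we have $\psi(x)=4|x|+6|x-1|$. The four brackets have minima $-2,2,6,6$ on $\ZZ$, so $\delta\geqslant12-8$. For $f=(2,2,2,0,0)$ we have $\psi(x)=3|x+1|+6|x-1|+|x-3|$. The minima are $2,6,10,10$, so $\delta\geqslant28-24$.
\end{proof}

\begin{prop}\label{prop:small}
The map $\br$ is small, and the factorizable system $(I_N)$ is isomorphic to the system $\br_*\CC\otimes\sgn^N[N]$.
\end{prop}

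\begin{proof}
Let $N\geqslant2$ and $g\in\Gamma$. Consider the open and closed part of $Q_{2N}$ with trivial monodromy at infinity. Its fiber over $N\cdot0+N\cdot x$, for $x\neq0$, contains $\Sp_{g,N}\times\Sp_{g^{-1},N}$. The two factors are isomorphic, since $g$ is conjugate to $g^{-1}$. Letting $x$ tend to $0$ and using the semicontinuity of the fiber dimension of a proper map, we get
\[ 2\dim\Sp_{g,N}\leqslant\dim\Sp_{1,2N}\leqslant\max\{N-\delta(\lambda)/2\mid\lambda\in\Lambda,\ N(\lambda)=2N\}. \]
By Lemma \ref{lem:delta}, the right side is at most $N-1$, and at most $N-2$ if $N$ is odd. For either parity of $N$ it follows that $2\dim\Sp_N<N-1$.

A stratum with multiplicities $N_1,\dots,N_k$ has codimension $\sum(N_j-1)$, and the fibers over it are $\prod\Sp_{N_j}$. So $\br$ is small, and $\br_*\CC[N]$ is the intermediate extension of the Hurwitz local system. The twist by $\sgn^N$ cancels the Koszul signs caused by the shifts. We thus obtain a factorizable system of intermediate extensions whose first term is given by $B_1$, and Theorem \ref{thm:ks} identifies it with $(I_N)$.
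\end{proof}

\section{Betti numbers of $\FK(n)$}\label{sec:yoneda}

We can now read the Yoneda groups off the fibers of $\br$. The subscript $m$ refers to the dual of the component of internal degree $m$ of $\Tor$.

\begin{prop}\label{prop:betti}
There are isomorphisms of $\Gamma$-modules, compatible with the decompositions of both sides by conjugacy classes of $\Gamma$,
\[ \Ext^i_B(\CC,\CC)_m\cong\bigoplus_{\lambda\in\Lambda_\QQ^+,\ N(\lambda)=m}H^{i-\delta(\lambda)}(\cH_\lambda)\otimes\sgn^m. \]
The same formula gives the dimension of $\Ext^i_{\FK(n)}(\CC,\CC)_m$.
\end{prop}

\begin{proof}
By Theorem \ref{thm:ks}, Proposition \ref{prop:small} and proper base change, the left side is $H_{m-i}(\Sp_m)\otimes\sgn^m$. The piece of $\Sp_m$ indexed by $\lambda$ has Borel--Moore homology $H^j(\cH_\lambda)$ in degree $2(m-\nu(\lambda))-j$, and this homology is pure. So all the connecting maps of the filtration in Proposition \ref{prop:paving} vanish. Finally, $m-i=2(m-\nu(\lambda))-j$ means that $i=\delta(\lambda)+j$.
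\end{proof}

\begin{rk}
The terms of the formula can be computed from the weights alone. Let $\gamma=\exp(2\pi i\lambda)$. The pullback of $\cH_\lambda$ to the full flag variety is a disjoint union of components of torus fixed loci in Springer fibers, for the centralizer of $\gamma$ in the exceptional group. Its cohomology is therefore spanned by algebraic cycles \cite{DLP}. If $c_\lambda$ is the number of elements of $\Gamma$ conjugate to $\gamma$ in $G$, the Hirzebruch--Riemann--Roch formula gives
\[ \sum_j\dim H^{2j}(\cH_\lambda)q^j=c_\lambda\int_{G^\gamma/P_\lambda}\ \prod_{\alpha(\lambda)\in\ZZ_{<0}}\frac{\alpha\,(1-qe^{-\alpha})}{1-e^{-\alpha}}\prod_{\mu(\lambda)\in\ZZ_{<0}}\frac{1-e^{-\mu}}{1-qe^{-\mu}}, \]
where a weight stands for the first Chern class of the associated line bundle.

For $n=3$, put $x=ut$. In the Poincar\'e series, the identity, the transpositions and the $3$-cycles contribute $(1+x^2)^2$, $3(x+x^3)$ and $2x^2$, each divided by $(1-x^2)(1-u^4t^6)$. The sum agrees with \cite{SV}.
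\end{rk}

\begin{cor}\label{cor:growth}
The bigraded Poincar\'e series of $\FK(n)$ is a rational function. For large $k$, both $\sum_{i\leqslant k}\dim\Ext^i_{\FK(n)}(\CC,\CC)$ and $\sum_{i\leqslant k}\dim\HH^i(\FK(n))$ lie between two positive multiples of $k^r$, where $r=2,4,8$ for $n=3,4,5$.
\end{cor}

\begin{proof}
If $\cH_\lambda\neq\emptyset$, then $60\lambda\in\Lambda$. Fix the class of $\lambda$ modulo $\Lambda$ and the signs of all the $\mu(\lambda)$ and $\alpha(\lambda)$. Then $\cH_\lambda$ is constant and $\delta$ is affine linear. By Lemma \ref{lem:delta}, $\delta(\lambda)\geqslant c\|\lambda\|-c'$ for some $c,c'>0$. This proves the rationality and the upper bound for $\Ext$. Writing $A=\FK(n)$, the radical filtration of $A$ gives $\dim\HH^i(A)\leqslant\dim A\cdot\dim\Ext_A^i(\CC,\CC)$.

The dominant $\lambda\in\Lambda$ with all $\mu(\lambda)\geqslant0$ fill a cone of dimension $r$, and for them $\cH_\lambda=G/P_\lambda$. Each one contributes an invariant class of trivial $\Gamma$-degree, in cohomological degree $\delta(\lambda)$. So the lower bound holds for $\Ext_A(\CC,\CC)^\Gamma=H^\bullet(A\#\CC\Gamma,\CC)$. Now $A$ is a left comodule algebra over $A\#\CC\Gamma$. Thus $M\mapsto M\otimes A$ is an exact functor from $A\#\CC\Gamma$-modules to $A$-bimodules that are free on the right, and its composite with $-\otimes_A\CC$ is the restriction to $A$. Hence $H^\bullet(A\#\CC\Gamma,\CC)$ embeds in $\HH^\bullet(A)$.
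\end{proof}

\section{Modules over the double as sheaves on a loop space}\label{sec:sheaves}

In this section we compare $\cM_+$ with sheaves on $[V(K)/G(K)]$. The link between the two is a functor with values in module systems.

\subsection{The loop space and its strata}

Our stacks are stacks on the site of reduced complex analytic spaces. For example, an $S$-point of $V(K)$ is a formal Laurent series whose coefficients are holomorphic maps $S\to V$. For a stack $\mathcal Z$, let $\Sh(\mathcal Z)$ be the limit, over all $S\to\mathcal Z$ and along inverse images, of the derived $\infty$-categories of sheaves on $S$. Direct images are the right adjoints of inverse images. We will use two standard properties.
\begin{enumerate}
\item[(S1)] Direct images under proper representable maps, and extensions by zero, are computed on each $S$. In particular they commute with base change.
\item[(S2)] Let $X_\ell=[V(O/z^\ell)/G(O/z^\ell)]$. The inverse image functor from a locally closed substack of $X_\ell$ to its preimage in $X$ is fully faithful. Indeed, on the simplicial schemes presenting these quotients, the map is a projection whose fiber is a product of affine lines.
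\end{enumerate}

Let $G(K)^0$ be the subgroup defined by $\val\chi=0$, and put
\[ \cY=\big[\{v\in V(K)\mid\Delta(v)\in zO,\ \Delta(v)\neq0\}/G(K)^0\big]. \]
In a family, the last condition is imposed at each point. For $a\geqslant1$ let $j_a:\cY_a\to\cY$ be the locally closed substack where $\val\Delta=a$. The union $\cY_{\leqslant b}$ of the strata with $a\leqslant b$ is open.

For an even integer $m$, let $X^m\subseteq X$ be the substack where $\Delta(v)\neq0$ and $\val\Delta(v)+m\geqslant1$. Choose $\eta\in\Lambda$ with $N(\eta)=m$, and define $\pi_m:X^m\to\cY$ by $v\mapsto z^\eta v$. Its fiber over $v$ is the set of $h\in\Gr$ with $\val\chi(h)=m$ and $h^{-1}v\in V(O)$.

\begin{lem}\label{lem:strata}
The map $\pi_m$ is proper and representable. Monodromy gives an equivalence $\cY_a\cong[\Gamma_a/\Gamma]$, where $\Gamma_a$ is the set of permutations of sign $(-1)^a$. Moreover, $\pi_m^{-1}(\cY_a)\cong[\Sp_{a-m}/\Gamma]$, and the map from this stack to $[\Gamma_a/\Gamma]$ factors through its image in $X_\ell$ for large $\ell$.
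\end{lem}

\begin{proof}
The map $G\times V^\circ\to V^\circ\times V^\circ$, $(h,v')\mapsto(hv',v')$, is finite. So the matrix coefficients of $h^{\pm1}$ are integral over the ring generated by the coordinates of $v$ and $h^{-1}v$ and the inverses of their discriminants. Since $\val\Delta$ is locally bounded in a family, the poles of $h$ on the fibers of $\pi_m$ are locally bounded. Hence $\pi_m$ is proper.

Consider a family $v$ in $\cY_a$ over $S$. By Hensel's lemma, its orbit contains all the families that agree with $v$ to a sufficiently high order in $z$. So we may assume that $v$ is a Laurent polynomial. Locally on $S$, it then defines a $\Gamma$-cover of the product of $S$ with a small punctured disc, and this cover is constant along $S$. Thus $v=hv_g$ for some $g$ and some holomorphic $h$, which is meromorphic at $z=0$ by the integrality above. The stabilizer of $v_g$ is the centralizer of $g$ in $\Gamma$. The number $\val\Delta(v_g)$ is even if and only if $g$ is even, and $\val\chi(h)$ can be any even integer. All the assertions follow.
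\end{proof}

For $\sigma$ as in the definition of $M(a,\sigma)$, define the \textbf{standard sheaf}
\[ \cS(a,\sigma)=j_{a!}(\sigma\otimes\sgn^a)[-a]. \]
Let $\cD\subseteq\Sh(\cY)$ be the thick subcategory generated by the standard sheaves.

We can choose $m$ so that $\pi_m$ is surjective over the support of $\sigma$, by taking $a-m=N(\lambda)$ for some $\lambda\in\xi+\Lambda$ with all $\mu(\lambda)\geqslant0$. As $\Sh(\cY_a)$ is semisimple, $\cS(a,\sigma)$ is then a direct summand of $\pi_{m*}\pi_m^*\cS(a,\sigma)$. We call \textbf{induced} the objects $\pi_{m*}\cG$, where $\cG$ is the inverse image of a constructible complex on some $X_\ell$ and has bounded $\val\Delta$ on its support. By Lemma \ref{lem:strata}, $\cD$ is contained in the thick subcategory generated by the induced objects.

\subsection{The functor to module systems}

Let $Y_N$ be the stack of triples $(x,P,v)$, together with a marking, of the following kind. Here $x\in\CC$, $P$ is a $G$-bundle on $\CC$, and $v$ is a section of $V_P$ that may have a pole at $x$. We require $\Delta(v)$ to be regular, with a divisor of degree $N$ that contains $x$. Isomorphisms of bundles are allowed to be meromorphic at $x$. Taking the divisor, and expanding in the coordinate $z-x$, gives maps
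\[ \Sym^N\CC\xleftarrow{\ p\ }Y_N\xrightarrow{\ \ev\ }\cY. \]
Define
\[ \Xi_N(F)=p_*\ev^*F\otimes\sgn^N[N+1]. \]
The marking and the monodromy at infinity make it $\cC$-valued.

A point of $\Gr$ determines a modification of $P$ at $x$. Therefore
\begin{equation}\label{eq:square}
Y_N\times_\cY X^m=Q_N^m:=\{(x,\kappa)\in\CC\times Q_{N-m}\mid\br(\kappa)+m\cdot x\geqslant x\}.
\end{equation}
The map $q:Q^m_N\to\Sym^N\CC$, $(x,\kappa)\mapsto\br(\kappa)+m\cdot x$, is proper. By (S1),
\begin{equation}\label{eq:induced}
p_*\ev^*\pi_{m*}\cG=q_*\ev^*\cG .
\end{equation}

\begin{lem}\label{lem:standard}
For $F\in\cD$, the complexes $\Xi_N(F)$ carry natural and compatible isomorphisms \eqref{eq:fact}. The sequence $\Xi(\cS(a,\sigma))$ is the module system of $M(a,\sigma)$.
\end{lem}

\begin{proof}
Over $\prod_j\Sym^{N_j}U_j$, the stack $Y_N$ is a disjoint union indexed by the disc that contains $x$. The $j$-th part is the product of an open part of $Y_{N_j}$ with open parts of the $Q_{N_l}$ for $l\neq j$, and $\ev$ depends only on the $j$-th factor. The K\"unneth morphism and Proposition \ref{prop:small} give a natural morphism \eqref{eq:fact}, compatible with refinements of the discs and with the braiding. It is an isomorphism on induced objects by \eqref{eq:induced}, hence on $\cD$.

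For the same reason, the direct image of $\ev^*F$ to $\CC\times\Sym^N\CC$, which remembers $x$, commutes with base change. For $F=\cS(a,\sigma)$ it is therefore extended by zero from the locus where $x$ has multiplicity exactly $a$. This locus is the complement of the hypersurface $x\in E$ in the space $\CC\times\Sym^{N-a}\CC$ of pairs $(x,E)$. On it, after the twist and the shift, our complex is locally an external product of $\sigma[1]$ with sheaves $I_l$. The open embedding is affine and the map $(x,E)\mapsto a\cdot x+E$ is finite. So $\Xi_N(\cS(a,\sigma))$ is perverse, and it is constructible for the stratification by multiplicities.

By Lemma \ref{lem:ks}, $\Xi(\cS(a,\sigma))=L(M)$ for some module $M$. The stalk at the origin is $\sigma[1]$ for $N=a$, and zero otherwise. So $\Tor^B_\bullet(\one,M)$ is $\sigma$, in homological degree $0$ and internal degree $a$. Thus $M$ is freely generated by its lowest component $\sigma$, and $M\cong M(a,\sigma)$.
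\end{proof}

\begin{lem}\label{lem:hom}
For $F\in\cD$ and all $i$, the functor $\Xi_a$ induces an isomorphism
\[ \Hom(\cS(a,\sigma),F[i])\longrightarrow\Hom\big(\Xi_a\cS(a,\sigma),\Xi_aF[i]\big). \]
\end{lem}

\begin{proof}
We first note that the map $\CC\times Q_N\to X_\ell$, given by the jet at $x$, is a submersion. Indeed, the map $\operatorname{ad}P\to V_P$ defined by $v$ is injective, with a torsion cokernel $T$. The tangent space of $Q_N$ is $H^0(T)$. It surjects onto $T_x/(z-x)^\ell T_x$, which is the tangent space of $X_\ell$.

We may assume that $F=\pi_{m*}\cG$ is induced, and we suppress the twists and shifts. Take $\ell$ large. Let $\iota:Z\to X_\ell$ be the locus where $\val\Delta=a-m$, and regard $\cG$ as a complex on $X_\ell$, extended by zero. By adjunction and (S2), the source of our map is
\[ \Hom_{X_\ell}(\iota_!\sigma,\cG[i])=\Hom_Z(\sigma,\iota^!\cG[i]). \]

The sheaf $\Xi_a\cS(a,\sigma)$ is the constant sheaf $\sigma$ on the main diagonal. The preimage of this diagonal in $Q_a^m$ is $\CC\times\Sp_{a-m}$, which is also the preimage of $Z$. Let $\iota'$ be its inclusion. By \eqref{eq:induced} and adjunction, the target of our map is
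\[ \Hom_{[(\CC\times\Sp_{a-m})/\Gamma]}(\sigma,\iota'^!\ev^*\cG[i]). \]
Since the jet map is a submersion, $\iota'^!\ev^*\cG=\ev^*\iota^!\cG$. Under these identifications, our map is the inverse image along
\[ [(\CC\times\Sp_{a-m})/\Gamma]\longrightarrow[\Sp_{a-m}/\Gamma]=\pi_m^{-1}(\cY_a)\longrightarrow Z. \]
Both inverse image functors are fully faithful, the second one by (S2).
\end{proof}

\subsection{The equivalence}

\begin{prop}\label{prop:equiv}
There is a fully faithful exact functor $\Phi:\cD\to D^b(\cM_+)$ with $\Phi(\cS(a,\sigma))=M(a,\sigma)$. Moreover, $L_N(H^i\Phi(F))$ is isomorphic to the $i$-th perverse cohomology sheaf of $\Xi_N(F)$, for all $F\in\cD$.
\end{prop}

\begin{proof}
Let $\cF\subseteq\cD$ consist of the iterated extensions of standard sheaves. By Lemma \ref{lem:standard}, $\Xi$ sends $\cF$ to module systems. So $\Phi=L^{-1}\Xi$ is a functor from $\cF$ to the modules with a Verma flag, and it takes triangles to short exact sequences. By Lemma \ref{lem:hom}, $\Hom(F,F'[i])=0$ for $F,F'\in\cF$ and $i<0$. Hence $\cF$ is an exact category whose extension groups are the groups $\Hom(F,F'[1])$ (see \cite{Jo}).

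Let $\cS=\cS(a,\sigma)$ and $F'\in\cF$. Lemmas \ref{lem:ks}(3) and \ref{lem:hom} identify two groups with $\Hom(\Xi_a\cS,\Xi_aF'[i])$, and so they give isomorphisms
\[ \theta^i:\Hom(\cS,F'[i])\longrightarrow\Ext^i_{\cM}(\Phi\cS,\Phi F'). \]
For $i=0,1$ these are the maps induced by $\Phi$. Since $\Xi_a$ and $L_a$ are exact, $\theta^i$ sends a composite of $i$ extension classes in $\cF$ to the Yoneda product of their images.

Now let $F_1\to F\to\cS$ be a triangle in $\cF$, and compare the two long exact sequences as far as the term $\Hom(\cS,F'[2])$. The five lemma and induction on the length of $F$ show that $\Phi$ is bijective on $\Hom$ and on $\Ext^1$ for all objects of $\cF$. It is therefore an equivalence of exact categories from $\cF$ onto the modules in $\cM_+$ with a Verma flag.

By Fact \ref{fact:verma}, these modules include the projectives of $\cM_+$ and are closed under kernels of epimorphisms. So their Yoneda groups are those of $\cM$, and composition of extension classes defines a morphism of $\delta$-functors
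\[ \Ext^i_\cM(\Phi F,\Phi F')\longrightarrow\Hom(F,F'[i]). \]
For $F=\cS$ it is inverse to $\theta^i$. Hence it is bijective for every $F\in\cF$.

Let $\mathcal P\subseteq\cF$ correspond to the projectives of $\cM_+$. We have shown that $\Hom(P,P'[i])=0$ for $P,P'\in\mathcal P$ and $i\neq0$, and $\mathcal P$ generates $\cD$ by Fact \ref{fact:verma}(3). Thus $\cD\cong K^b(\mathcal P)$, which embeds in $D^b(\cM_+)$. If $F$ is given by a complex $P^\bullet$ in $\mathcal P$, then the perverse cohomology of $\Xi_N(F)$ is the cohomology of the complex of perverse sheaves $\Xi_N(P^\bullet)=L_N(\Phi P^\bullet)$. This proves the last assertion.
\end{proof}

\section{Algebraic structure of the cohomology of the double}\label{sec:ring}

It remains to find the sheaves that correspond to the trivial modules and to compute the morphisms between them. For an even integer $m\geqslant2$, put $\cU_m=\pi_{m*}\CC[-m]$. For $b\geqslant m$, let $\cU_m^b$ be the extension by zero of its restriction to $\cY_{\leqslant b}$. It lies in the thick subcategory $\cD_b\subseteq\cD$ generated by the $\cS(a,\sigma)$ with $a\leqslant b$.

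\begin{lem}\label{lem:geom}
For even integers $m,m'\geqslant2$ there are maps
\[ \cA^i_{m-m'}\longrightarrow\Hom(\cU^b_m,\cU^b_{m'}[i]). \]
They take products to composites and commute with restriction from $b+1$ to $b$. For fixed $i$, $m$ and $m'$, they are bijective when $b$ is large.
\end{lem}

\begin{proof}
The fiber product $X^{m'}\times_\cY X^m$ over $\cY_{\leqslant b}$ is the open substack $\cR^b$ of $\cR_{m-m'}$ where $\val\Delta(v)\leqslant b-m'$. By adjunction, (S1) and (S2), the group on the right is $H^{i+m-m'}(\cR^b,\pr^!\CC)$. Our map is the restriction to $\cR^b$.

Write $\pi,\pi',\pi''$ for three of the maps $\pi_m$. The composite of $c:\pi'^*\pi_*\CC\to\CC$ and $c':\pi''^*\pi'_*\CC\to\CC$ corresponds, up to shifts, to
\[ \pi''^*\pi_*\CC\longrightarrow\pi''^*\pi'_*\pi'^*\pi_*\CC\xrightarrow{\ c\ }\pi''^*\pi'_*\CC\xrightarrow{\ c'\ }\CC. \]
By base change, the second term is the direct image of the constant sheaf on the stack of three bundles. The first arrow is induced by forgetting the middle bundle, and the second is the pullback of $c$. This is the product described in Subsection \ref{ss:coulomb}.

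Let $k(\lambda,b)$ be the codimension in $\cR_\lambda$ of the complement of $\cR^b$. For fixed $\lambda$ it tends to infinity with $b$. Otherwise the irreducible components of smallest codimension of these decreasing closed sets would eventually stabilize, and $\Delta$ would vanish on a translate of some $z^lV(O)$. The complement of $\cR^b$ in $\cR_\lambda$ contributes to $H^\bullet(\cR,\pr^!\CC)$ only in degrees $\geqslant2\nu(\lambda)+2k(\lambda,b)$. By Lemma \ref{lem:delta}, only finitely many $\lambda$ with $N(\lambda)=m-m'$ have $\nu(\lambda)$ below a given bound. So the restriction is bijective in any given degree when $b$ is large.
\end{proof}

Let $\cM_{>b}$ be the Serre subcategory of modules living in degrees $>b$. Let $\cT_b$ be the quotient of $D^b(\cM_+)$ by the complexes with cohomology in $\cM_{>b}$.

\begin{lem}\label{lem:alg}
The functor $\Phi$ induces a fully faithful functor $\cD_b\to\cT_b$, which sends $\cU_m^b$ to an object isomorphic to $\one\langle m\rangle$. For fixed $i$, $m$, $m'$ and large $b$,
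\[ \Hom_{\cT_b}(\one\langle m\rangle,\one\langle m'\rangle[i])=\Ext^i_\cM(\one\langle m\rangle,\one\langle m'\rangle). \]
\end{lem}

\begin{proof}
By Fact \ref{fact:verma}(1), $\Ext^\bullet(M(a,\sigma),M)=0$ if $a\leqslant b$ and $M\in\cM_{>b}$. Together with Proposition \ref{prop:equiv}, this gives the full faithfulness.

Let $N\leqslant b$. Then $\ev$ maps $Y_N$ into $\cY_{\leqslant b}$, and $Q_N^m=\CC\times Q_{N-m}$. By \eqref{eq:induced} and Proposition \ref{prop:small}, $\Xi_N(\cU_m^b)$ is the direct image of $\CC[1]\boxtimes I_{N-m}$ under the finite map $(x,E)\mapsto m\cdot x+E$. In particular it is perverse. By Proposition \ref{prop:equiv} and Lemma \ref{lem:ks}(2), $H^i\Phi(\cU_m^b)\in\cM_{>b}$ for $i\neq0$. For $M=H^0\Phi(\cU^b_m)$, the stalks at the origin give
\[ \Tor^B_\bullet(\one,M)_N\cong\Tor_\bullet^B(\one,\one)_{N-m}\qquad(N\leqslant b). \]
So $M_m=\one$, and taking Euler characteristics shows that the Hilbert series of $M$ is $t^m$ modulo $t^{b+1}$. Thus $M$ has one composition factor $\one\langle m\rangle$, and all the others lie in $\cM_{>b}$.

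Finally, take a projective resolution of $\one\langle m\rangle$ in $\cM_+$. For large $b$, its first $i+2$ terms have no nonzero maps to objects of $\cM_{>b}$, so morphisms out of them do not change on passing to $\cT_b$. The next syzygy contributes to neither side of the formula, since neither category has negative extensions between modules.
\end{proof}

We now have everything needed for the main theorem.

\begin{thm}\label{thm:main}
Let $n\in\{3,4,5\}$, let $D$ be the Drinfeld double of $\FK(n)\#\CC S_n$, and let $(G,V)$ be as in \eqref{eq:table}. There is an isomorphism of bigraded algebras
\[ H^\bullet(D,\CC)\cong\cA(G,V). \]
\end{thm}

\begin{proof}
The morphism $\cU_m^b\to\cU^{b+1}_m$ becomes an isomorphism in $\cT_b$, because its cone is built from the sheaves $\cS(b+1,\sigma)$. The isomorphisms $\Phi(\cU^b_m)\cong\one\langle m\rangle$ of Lemma \ref{lem:alg} are unique up to a scalar, so we can choose them compatibly for all $b$.

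Write $H=H^\bullet(D,\CC)$. Letting $b$ tend to infinity in Lemmas \ref{lem:geom} and \ref{lem:alg}, we obtain isomorphisms
\[ \varphi_m:\cA_d\longrightarrow\Ext_\cM(\one\langle m+d\rangle,\one\langle m\rangle)=H_d \]
for all even $m$ and $d$ with $m,m+d\geqslant2$. They preserve the cohomological degree, and
\[ \varphi_m(xy)=\varphi_m(x)\varphi_{m+d}(y)\qquad(x\in\cA_d), \]
whenever both sides are defined. By Fact \ref{fact:bfn}, $H$ is then concentrated in even degrees, so it is commutative, and it is a domain. We only have to make $\varphi_m$ independent of $m$.

Fix a nonzero bihomogeneous element $w\in\cA_2$. For $x\in\cA_d$, the equality $xw=wx$ gives
\begin{equation}\label{eq:twist}
\varphi_m(x)\varphi_{m+d}(w)=\varphi_m(w)\varphi_{m+2}(x).
\end{equation}
Let $c_m=\varphi_{m+2}(w)/\varphi_m(w)$, an element of the field of fractions of $H$. Taking $d=2$ in \eqref{eq:twist}, we see that multiplication by $c_m$ preserves the bihomogeneous component of $H$ that contains $\varphi_m(w)$. This component is finite dimensional, so $c_m$ is algebraic over $\CC$, and $c_m\in\CC^\times$.

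We now rescale the isomorphisms $\Phi(\cU_m^b)\cong\one\langle m\rangle$, one $m$ after another, so that $\varphi_m(w)$ does not depend on $m$. Cancelling this element in \eqref{eq:twist} gives $\varphi_m(x)=\varphi_{m+2}(x)$ for all $x$. The common value is the required isomorphism of algebras.
\end{proof}

Combining the theorem with Fact \ref{fact:bfn}, we obtain the following description. The series below is the monopole formula of \cite{CHZ}.

\begin{cor}\label{cor:monopole}
The algebra $H^\bullet(D,\CC)$ is a normal domain of Krull dimension $4$, $8$ or $16$, for $n=3$, $4$ or $5$. Its Hilbert series is
\[ \sum_{i,m}\dim H^i(D,\CC)_m\,u^it^m=\sum_{\lambda\in\Lambda^+}\frac{u^{\sum_\mu|\mu(\lambda)|-\sum_\alpha|\alpha(\lambda)|}\ t^{N(\lambda)}}{\prod_{j=1}^r\big(1-u^{2d_j(\lambda)}\big)}, \]
where $d_1(\lambda),\dots,d_r(\lambda)$ are the degrees of the basic invariants of the stabilizer of $\lambda$ in the Weyl group of $G$. For $n=3$ and $t=1$ it equals
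\[ \frac{1+u^2+6u^4+u^6+u^8}{(1-u^2)^2(1-u^4)^2}. \]
\end{cor}

\begin{thebibliography}{99}
\small
\bibitem{AAHLRV} N. Andruskiewitsch, I. Angiono, I. Heckenberger, S. Lentner, C. Reiher and L. Vendramin, \emph{Higher Fomin--Kirillov algebras are infinite-dimensional}, arXiv:2610.10144.
\bibitem{BGS} A. Beilinson, V. Ginzburg and W. Soergel, \emph{Koszul duality patterns in representation theory}, J. Amer. Math. Soc. 9 (1996).
\bibitem{Be} Yu. Bespalov, \emph{Crossed modules and quantum groups in braided categories}, Appl. Categ. Structures 5 (1997).
\bibitem{BD} Yu. Bespalov and B. Drabant, \emph{Hopf (bi-)modules and crossed modules in braided monoidal categories}, J. Pure Appl. Algebra 123 (1998).
\bibitem{BFS} R. Bezrukavnikov, M. Finkelberg and V. Schechtman, \emph{Factorizable sheaves and quantum groups}, Lecture Notes in Math. 1691, Springer, 1998.
\bibitem{BKV} A. Bouthier, D. Kazhdan and Y. Varshavsky, \emph{Perverse sheaves on infinite-dimensional stacks, and affine Springer theory}, Adv. Math. 408 (2022).
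\bibitem{BFN} A. Braverman, M. Finkelberg and H. Nakajima, \emph{Towards a mathematical definition of Coulomb branches of $3$-dimensional $\mathcal N=4$ gauge theories, II}, Adv. Theor. Math. Phys. 22 (2018).
\bibitem{Ch} K. Chang, \emph{Hurwitz spaces, Nichols algebras, and Igusa zeta functions}, arXiv:2306.10446.
\bibitem{CHZ} S. Cremonesi, A. Hanany and A. Zaffaroni, \emph{Monopole operators and Hilbert series of Coulomb branches of $3d$ $\mathcal N=4$ gauge theories}, J. High Energy Phys. (2014).
\bibitem{DLP} C. De Concini, G. Lusztig and C. Procesi, \emph{Homology of the zero-set of a nilpotent vector field on a flag manifold}, J. Amer. Math. Soc. 1 (1988).
\bibitem{FK} S. Fomin and A. N. Kirillov, \emph{Quadratic algebras, Dunkl elements, and Schubert calculus}, Progr. Math. 172, Birkh\"auser, 1999.
\bibitem{GG} G. A. Garc\'ia and A. Garc\'ia Iglesias, \emph{Finite dimensional pointed Hopf algebras over $\mathbb S_4$}, Israel J. Math. 183 (2011).
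\bibitem{GaK} N. Garner and O. Kivinen, \emph{Generalized affine Springer theory and Hilbert schemes on planar curves}, Int. Math. Res. Not. (2023).
\bibitem{GK} V. Ginzburg and S. Kumar, \emph{Cohomology of quantum groups at roots of unity}, Duke Math. J. 69 (1993).
\bibitem{GKM} M. Goresky, R. Kottwitz and R. MacPherson, \emph{Purity of equivalued affine Springer fibers}, Represent. Theory 10 (2006); arXiv:math/0305141.
\bibitem{He} E. Herscovich, \emph{An elementary computation of the cohomology of the Fomin--Kirillov algebra with $3$ generators}, Homology Homotopy Appl. 22 (2020).
\bibitem{HL} E. Herscovich and Z. Li, \emph{Hochschild and cyclic (co)homology of the Fomin--Kirillov algebra on $3$ generators}, J. Noncommut. Geom. 18 (2024).
\bibitem{HKW} J. Hilburn, J. Kamnitzer and A. Weekes, \emph{BFN Springer theory}, Comm. Math. Phys. 402 (2023).
\bibitem{Jo} P. J{\o}rgensen, \emph{Abelian subcategories of triangulated categories induced by simple minded systems}, Math. Z. 301 (2022).
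\bibitem{KS} M. Kapranov and V. Schechtman, \emph{Shuffle algebras and perverse sheaves}, Pure Appl. Math. Q. 16 (2020); arXiv:1904.09325.
\bibitem{Li} Z. Li, Ph.D. thesis, Universit\'e Grenoble Alpes.
\bibitem{MS} A. Milinski and H.-J. Schneider, \emph{Pointed indecomposable Hopf algebras over Coxeter groups}, Contemp. Math. 267 (2000).
\bibitem{PV} B. Pogorelsky and C. Vay, \emph{Verma and simple modules for quantum groups at non-abelian groups}, Adv. Math. 301 (2016).
\bibitem{SV} D. \c{S}tefan and C. Vay, \emph{The cohomology ring of the $12$-dimensional Fomin--Kirillov algebra}, Adv. Math. 291 (2016).
\bibitem{Ve} L. Vendramin, \emph{Nichols algebras associated to the transpositions of the symmetric group are twist-equivalent}, Proc. Amer. Math. Soc. 140 (2012).
\bibitem{WY} D. Wright and A. Yukie, \emph{Prehomogeneous vector spaces and field extensions}, Invent. Math. 110 (1992).
\bibitem{Zh} Y. Zhang, \emph{On the Fomin--Kirillov algebras}, arXiv:2610.20033.
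\end{thebibliography}

\end{document}
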